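\documentclass[10pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[T1]{fontenc}
\usepackage[centering,vscale=0.75,hscale=0.78]{geometry}
\usepackage[hidelinks]{hyperref}

\theoremstyle{plain}
\newtheorem{thmintro}{Theorem}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defin}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cH}{\mathcal H}
\newcommand{\cO}{\mathcal O}
\newcommand{\cS}{\mathcal S}
\newcommand{\fp}{\mathfrak p}
\newcommand{\rB}{\mathrm B}
\newcommand{\rH}{\mathrm H}
\newcommand{\dR}{\mathrm{dR}}
\newcommand{\Dol}{\mathrm{Dol}}
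\newcommand{\GL}{\mathrm{GL}}
\newcommand{\rU}{\mathrm U}
\newcommand{\Aff}{\mathrm{Aff}}
\newcommand{\Sch}{\mathrm{Sch}}
\newcommand{\PSh}{\mathrm{PSh}}
\newcommand{\Perf}{\mathrm{Perf}}
\newcommand{\Rep}{\mathrm{Rep}}
\newcommand{\Har}{\mathrm{Har}}
\newcommand{\bfPerf}{\mathbf{Perf}}
\newcommand{\bfVect}{\mathbf{Vect}}
\DeclareMathOperator{\Fun}{Fun}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator*{\colim}{colim}

\begin{document}

\title{A nonabelian Hodge theorem for perfect complexes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X$ be a smooth complex projective variety of any dimension. We prove that the Dolbeault, de Rham and Betti moduli stacks of perfect complexes on $X$ have the same homotopy type, compatibly with direct sums. This homotopy type depends only on the fundamental group of $X$: it is the infinite loop space of its deformation $K$-theory. The main step shows that each of the three stacks is, topologically, the group completion of its substack of vector bundles.
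\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Nonabelian Hodge theory relates three kinds of objects on a connected smooth complex projective variety $X$: representations of the fundamental group, flat connections, and semistable Higgs bundles with vanishing rational Chern classes. It grew out of work of N.~Hitchin, S.~Donaldson, K.~Corlette and C.~Simpson. Its global form is a statement about coarse moduli spaces:

\begin{thmintro}[{C.~Simpson, \cite[\S 7]{SimII}}] \label{thm:Simpson}
For every rank $r$ there are homeomorphisms
\[ M_{\Dol}(X,r) \simeq M_{\dR}(X,r) \simeq M_{\rB}(X,r). \]
\end{thmintro}

The first homeomorphism comes from harmonic metrics and is not holomorphic. The second is the Riemann--Hilbert correspondence.

In order to reach beyond the fundamental group, one replaces vector bundles by perfect complexes. This gives three higher stacks
\[ \bfPerf_{\Dol}(X), \qquad \bfPerf_{\dR}(X), \qquad \bfPerf_{\rB}(X), \]
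which are locally geometric \cite{SimGeo,TV}. We recall their definitions in Section~\ref{sec:stacks}. The second half of Theorem~\ref{thm:Simpson} has been extended to them: by work of M.~Porta \cite{Porta} and of J.~Holstein and M.~Porta \cite{HP}, the de Rham and Betti stacks have equivalent analytifications. Recently J.~Kryczka, Y.~Tanaka and S.-T.~Yau \cite{KTY}, in their study of shifted twistor structures, showed that this equivalence respects shifted symplectic forms.

Less is known about the first half. The Dolbeault and de Rham stacks have the same complex points, by the equivalence of differential graded categories in \cite[\S 3]{SimHiggs}. However, this identification is already discontinuous on framed vector bundles \cite[\S 7]{SimII}, so it gives no map of stacks. One therefore compares topological invariants. For stacks of vector bundles on a curve, B.~Davison \cite{Davison} and Davison--Hennecart--Schlegel Mejia \cite{DHS} did this for Borel--Moore homology. Their arguments take place over the coarse moduli space, and the stacks of perfect complexes have no good moduli space. To our knowledge, no global comparison between $\bfPerf_{\Dol}(X)$ and $\bfPerf_{\dR}(X)$ has been available for general $X$, even in rational cohomology.

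Every stack $F$ over $\C$ has an underlying homotopy type $|F|$. We are thus led to two questions:
\begin{enumerate}
\item do the three stacks of perfect complexes have the same homotopy type?
\item If they do, how does it depend on $X$?
\end{enumerate}
We answer both. For a finitely generated group $\Gamma$, write $K^{\mathrm{def}}(\Gamma)$ for the general linear version of Carlsson's deformation $K$-theory (see \cite{Ramras}). It is the connective spectrum obtained by group completing $\coprod_r \mathrm{Hom}(\Gamma,\GL_r(\C))_{h\GL_r(\C)}$ under block sum.

\begin{thmintro}[{cf.\ Theorem~\ref{thm:main}}] \label{thm:intro_main}
Let $X$ be a connected smooth complex projective variety with a base point $x$. There are equivalences of infinite loop spaces
\[ |\bfPerf_{\Dol}(X)| \simeq |\bfPerf_{\dR}(X)| \simeq |\bfPerf_{\rB}(X)| \simeq \Omega^\infty K^{\mathrm{def}}(\pi_1(X,x)). \]
\end{thmintro}

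\begin{rem}
The stack $\bfPerf_{\rB}(X)$ depends on the higher homotopy of $X$. For instance, its tangent complex at the trivial local system computes all of $\rH^*(X;\C)$. Theorem~\ref{thm:intro_main} shows that this dependence disappears from its homotopy type. If $X$ is simply connected, all three stacks have the homotopy type of $\mathbb Z\times \rB\rU$.
\end{rem}

The main new ingredient is algebraic. Write $\bfVect_\star(X)\subset\bfPerf_\star(X)$ for the substack of vector bundles placed in degree zero.

\begin{thmintro}[{cf.\ Theorem~\ref{thm:group_completion}}] \label{thm:intro_gp}
For $\star\in\{\rB,\dR,\Dol\}$, the map $|\bfVect_\star(X)|\to|\bfPerf_\star(X)|$ is a group completion with respect to direct sum. For $\star=\rB$, this holds for every connected finite CW complex $X$.
\end{thmintro}

For coherent sheaves on a projective variety, statements of this kind rest on resolutions by vector bundles. Such resolutions are not available here, for two reasons. A complex with locally constant cohomology need not be a complex of local systems, and a family of representations over a closed subscheme need not extend to the ambient scheme. We get around this by testing on henselian valuation rings. Over such a ring, the theorem of the heart deals with the first difficulty. For the second, we show that every torsion object has a finite filtration whose graded pieces do admit resolutions. Theorem~\ref{thm:intro_main} is then reduced to the case of vector bundles, which we deduce from Simpson's compactness results for harmonic bundles.

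\begin{rem}
Theorem~\ref{thm:intro_main} concerns the homotopy types of the entire stacks. We do not construct a homeomorphism, and we do not compare the individual quasi-compact open substacks obtained by bounding the ranks of the cohomology.
\end{rem}

\begin{rem}
Several of our tools come from elsewhere. The link between realizations of moduli stacks and Waldhausen's construction is due to A.~Blanc \cite{Blanc}, and Lemma~\ref{lem:Segal} is his argument. Testing $K$-theoretic statements on valuation rings is an established method, see for example \cite{KM}. The comparison of lattices with arbitrary modules goes back, for finite groups, to R.~Swan \cite{Swan}. Lemma~\ref{lem:core} extends, and uses, the retraction theorem of A.~Neeman and G.~Schwarz \cite{Neeman,Schwarz}.
\end{rem}

\bigskip
\paragraph{\textbf{Notations}}
Rings are ordinary commutative $\C$-algebras, and fields count as valuation rings. We write $\Aff\subset\Sch$ for the categories of affine, respectively separated, schemes of finite type over $\C$. The $\infty$-category of spaces is $\cS$, and a \emph{prestack} is an object of $\PSh(\Aff)=\Fun(\Aff^{\mathrm{op}},\cS)$. Derived stacks are regarded as prestacks by restriction. We write $\cC^\simeq$ for the maximal subgroupoid of an $\infty$-category $\cC$, and $Y_{hG}$ for a homotopy quotient. Complexes are indexed cohomologically, and $K$-theory is connective.

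\section{Review of topological realization}

We refer to \cite{SimTop} and \cite[\S 3]{Blanc} for the material of this section.

\begin{defin}
The \emph{topological realization} $|-|\colon\PSh(\Aff)\to\cS$ is the colimit preserving functor that sends $S\in\Aff$ to the homotopy type of $S(\C)$, with its analytic topology.
\end{defin}

This functor commutes with finite products, since it does so on representable objects. As $\C$ is contractible, it takes $\mathbb A^1$-homotopy equivalences to equivalences. For any $S\in\Sch$ one has $|S|\simeq S(\C)$.

Given a prestack $F$ and a ring $V$, the \emph{stalk} of $F$ at $V$ is the filtered colimit of the spaces $F(R)$, where $R$ runs through the finitely generated subalgebras of $V$.

\begin{lem} \label{lem:stalks}
Let $f\colon F\to G$ be a morphism of prestacks which is an equivalence on stalks at all henselian valuation rings. Then $|f|$ is an equivalence.
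\end{lem}

\begin{proof}
Left Kan extension from $\Aff$ to $\Sch$ changes neither the stalks nor the realization, so we may work in $\PSh(\Sch)$. The functor $S\mapsto S(\C)$ preserves the empty object. It takes Nisnevich squares to homotopy pushouts \cite{DI}. It does the same for abstract blow-up squares: these give pushouts of topological spaces by properness, and closed immersions give cofibrations by triangulation.

By Voevodsky's theorem on bounded cd-structures \cite{VoeCD,VoeCdh}, it follows that $|-|$ factors through the $\infty$-category of hypercomplete cdh sheaves. Stalks at henselian valuation rings form a conservative family of points for the cdh topology \cite{GK}. Hence $f$ becomes an equivalence of hypercomplete cdh sheaves.
\end{proof}

We will apply this lemma to Waldhausen's construction. For an exact category or a stable $\infty$-category $\cC$, let $S_n\cC$ be the space of filtered objects $0=E_0\to E_1\to\dots\to E_n$, the maps being admissible monomorphisms in the exact case. Then $S_1\cC=\cC^\simeq$, the space $\colim S_\bullet\cC$ is connected, and its loop space is $K(\cC)$. We need the following results.

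\begin{thm} \label{thm:K}
Each of the following inclusions induces an equivalence on $K$-theory.
\begin{enumerate}
\item \emph{(Resolution, \cite[\S 4]{Quillen}.)} A full subcategory $\cE$ of an abelian category $\cB$, closed under extensions and subobjects, such that every object of $\cB$ is a quotient of an object of $\cE$.
\item \emph{(D\'evissage, \cite[\S 5]{Quillen}.)} A nonempty full subcategory $\cB$ of an abelian category $\cA$, closed under subobjects, quotients and finite sums, such that every object of $\cA$ has a finite filtration with graded pieces in $\cB$.
\item \emph{(Theorem of the heart, \cite{Barwick}.)} The heart of a bounded $t$-structure on a stable $\infty$-category.
\end{enumerate}
\end{thm}

\section{Betti, de Rham and Dolbeault stacks} \label{sec:stacks}

Fix a connected smooth projective variety $X$, an ample line bundle on it, and a point $x\in X(\C)$. Put $\Gamma=\pi_1(X,x)$, and let $P_0$ be the Hilbert polynomial of $\cO_X$. In the statements of Sections~\ref{sec:stacks} to~\ref{sec:gp} about the Betti case, $X$ may be any pointed connected finite CW complex.

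For a field $k\supset\C$, let $\cH_{\dR}(k)$ be the category of coherent sheaves on $X_k$ with a $k$-linear flat connection. Let $\cH_{\Dol}(k)$ be the category of Gieseker semistable torsion-free Higgs sheaves on $X_k$ with vanishing rational Chern classes, together with the zero sheaf. Membership in $\cH_{\Dol}(k)$ can be tested after any field extension.

\begin{lem} \label{lem:H}
Let $\star\in\{\dR,\Dol\}$.
\begin{enumerate}
\item The objects of $\cH_\star(k)$ are locally free. This category is closed under kernels, cokernels and extensions.
\item Let $Q$ be a quotient of an object of $\cH_\star(k)$, compatibly with the connection or the Higgs field. If the Hilbert polynomial of $Q$ is a multiple of $P_0$, then $Q\in\cH_\star(k)$.
\end{enumerate}
\end{lem}

\begin{proof}
The de Rham case is classical. In the Dolbeault case, the Lefschetz principle reduces us to the complex numbers. The semistable Higgs sheaves whose Hilbert polynomial is a multiple of $P_0$ form an abelian category of finite length, closed under kernels, cokernels and extensions in all Higgs sheaves. By \cite[Theorem 2]{SimHiggs}, an object of $\cH_{\Dol}$ is an iterated extension of slope stable Higgs bundles with vanishing Chern classes. So $\cH_{\Dol}$ is a Serre subcategory of this abelian category, and it consists of vector bundles. This proves (1).

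In (2), the kernel of the quotient map is a subsheaf of a semistable sheaf, and its Hilbert polynomial is a multiple of $P_0$. It is therefore semistable. Hence $Q$ is a quotient in the above abelian category, and it lies in the Serre subcategory $\cH_{\Dol}$.
\end{proof}

\begin{defin}
Let $R$ be a ring. We define three $R$-linear stable $\infty$-categories.
\begin{enumerate}
\item $\cC_{\rB}(R)=\Fun(X,\Perf(R))$, where $X$ stands for its homotopy type.
\item $\cC_{\dR}(R)$ consists of the complexes of quasi-coherent $\mathcal D_X\otimes R$-modules that are perfect over $\cO_{X_R}$.
\item $\cC_{\Dol}(R)$ consists of the complexes $E$ of quasi-coherent $\Sym(T_X)\otimes R$-modules that are perfect over $\cO_{X_R}$, and such that $\rH^i(E\otimes^L_R k)\in\cH_{\Dol}(k)$ for every $i$ and every residue field $k$ of $R$.
\end{enumerate}
We let $\bfPerf_\star(X)$ be the prestack $R\mapsto\cC_\star(R)^\simeq$.
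\end{defin}

The last two prestacks are the fibers over $1$ and $0$ of the Hodge stack of \cite{SimGeo}. Direct sum makes each of them a commutative monoid in prestacks, so that $|\bfPerf_\star(X)|$ is an $\mathbb E_\infty$-space. We drop the subscript from $\cC_\star$ and $\cH_\star$ when the cases are treated together.

Derived restriction to $x$ defines an exact $R$-linear functor
\[ \omega\colon\cC(R)\to\Perf(R), \]
compatible with base change. Let $\cE(R)\subset\cC(R)$ be the full subcategory of those $E$ for which $\omega(E)$ is a projective module in degree zero. It is closed under extensions. We let $\bfVect_\star(X)$ be the prestack $R\mapsto\cE(R)^\simeq$.

\begin{lem} \label{lem:basic}
\begin{enumerate}
\item The functor $\omega$ is conservative. The category $\cE(R)$ is the ordinary category of representations of $\Gamma$ on finite projective $R$-modules, respectively of vector bundles on $X_R$ with a relative flat connection, respectively of Higgs bundles on $X_R$ with fibers in $\cH_{\Dol}$.
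\item The complexes $\RHom_{\cC(R)}(E,F)$ commute with base change in $R$.
\item The functor $R\mapsto\cE(R)$ commutes with filtered colimits.
\end{enumerate}
\end{lem}

\begin{proof}
In the Betti case, all three statements hold because $X$ is a connected finite complex. Consider the other two cases.

The cohomology sheaves of each fiber $E\otimes^L_Rk$ are locally free on the connected variety $X_k$, so their ranks can be read off at $x$. If $\omega(E)=0$, all fibers of the perfect complex $E$ vanish, and so $E=0$. If $\omega(E)$ is projective in degree zero, all fibers are vector bundles in degree zero, and so is $E$. This proves (1).

The complex $\RHom(E,F)$ is the hypercohomology of the de Rham or Higgs complex of $E^\vee\otimes F$. It has a finite filtration with graded pieces $\mathrm R\Gamma(X_R,E^\vee\otimes F\otimes\Omega^i_X)[-i]$, which gives (2).

For (3), a bundle with a connection or a Higgs field is defined by finitely presented data, and so are morphisms between such bundles. In the Dolbeault case one uses in addition that semistability and the vanishing of Chern classes are open conditions \cite{SimI}.
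\end{proof}

\section{$t$-structures over valuation rings}

Let $V$ be a valuation ring. Every finitely presented $V$-module is a finite direct sum of copies of $V$ and of modules $V/\pi$. The standard $t$-structure therefore restricts to a bounded $t$-structure on $\Perf(V)$, whose heart consists of the finitely presented modules.

The same holds for perfect complexes on $X_V$. Indeed, a $V$-flat $\cO_{X_V}$-module of finite type is finitely presented \cite[I.3.4.6]{RG}, so $\cO_{X_V}$ is coherent. Moreover, the first syzygy of a finitely presented module is $V$-flat. Since the fibers of $X_V$ are smooth, this syzygy has finite Tor-dimension. Thus all finitely presented $\cO_{X_V}$-modules are perfect.

\begin{prop} \label{prop:t}
The category $\cC(V)$ is closed under the standard truncations. The resulting $t$-structure is bounded, and $\omega$ is $t$-exact.
\end{prop}

\begin{proof}
In the Betti case truncations are computed pointwise, and there is nothing more to prove.

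In the other cases, let $E\in\cC(V)$ be concentrated in degrees $\le0$, and put $M=\rH^0(E)$. By induction on the amplitude, the first assertion will follow once we know that $M\in\cC(V)$. We have seen that $M$ is perfect over $\cO_{X_V}$. Let $k$ be the residue field of any prime of $V$, and let $F$ be the fraction field. The sheaves $\Tor_i^V(M,k)$ vanish for $i\ge2$, and
\[ M\otimes_Vk=\rH^0(E\otimes^L_Vk)\in\cH(k). \]
In particular $M\otimes_VF\in\cH(F)$. The truncation triangle also gives a surjection
\[ \rH^{-1}(E\otimes^L_Vk)\longrightarrow\Tor_1^V(M,k). \]
Each complex $\mathrm R\Gamma(X_V,M(m))$ is perfect over $V$, so it has the same Euler characteristic over $k$ and over $F$. In terms of Hilbert polynomials, this reads
\[ P(\Tor_1^V(M,k))=P(M\otimes_Vk)-P(M\otimes_VF). \]
The right hand side is a multiple of $P_0$. Lemma~\ref{lem:H}(2) now shows that $\Tor_1^V(M,k)\in\cH(k)$. Hence $M\in\cC(V)$. Boundedness is clear.

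It remains to see that $\omega(M)$ lies in degree zero when $M$ is in the heart. Take for $k$ the residue field of the maximal ideal. The complex $M\otimes^L_Vk$ has locally free cohomology in degrees $-1$ and $0$, so $\omega(M)\otimes^L_Vk$ is concentrated in these degrees. Thus $\omega(M)$ is represented by a complex $V^a\to V^b$. This map is injective after tensoring with $F$, because $M\otimes_VF$ is a vector bundle. It is therefore injective.
\end{proof}

Let $\cA(V)$ be the heart. The functor $\omega$ is exact and faithful on $\cA(V)$, and $\cE(V)$ consists of the objects $M\in\cA(V)$ with $\omega(M)$ torsion-free. In particular, $\cE(V)$ is closed under subobjects in $\cA(V)$.

\begin{lem} \label{lem:flat}
Let $\pi$ be a nonzero element of the maximal ideal of $V$. Let $M\in\cA(V)$ be such that $\omega(M)$ is a free $V/\pi$-module. Then $M$ is obtained by restriction of scalars from an object of $\cE(V/\pi)$.
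\end{lem}

\begin{proof}
The Betti case is obvious. In the other cases, $\pi M=0$ because $\omega$ is faithful. Every finitely generated ideal of $V/\pi$ is generated by a divisor $a$ of $\pi$, and
\[ \Tor_1^{V/\pi}(V/a,M)=\ker(a\colon M\to M)\big/(\pi/a)M . \]
This is an object of $\cA(V)$ which is killed by $\omega$, so it vanishes. Hence $M$ is flat over $V/\pi$. It is finitely presented, and its fibers belong to $\cH$, so they are locally free. By the fiberwise criterion for flatness, $M$ is a vector bundle on $X_{V/\pi}$.
\end{proof}

Let $\cB(V)\subset\cA(V)$ be the full subcategory of quotients of objects of $\cE(V)$. We do not claim that it is closed under extensions. The next statement is the key point of the paper.

\begin{prop} \label{prop:filtration}
Suppose that $V$ is henselian. Then every object of $\cA(V)$ has a finite filtration with graded pieces in $\cB(V)$.
\end{prop}

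\begin{proof}
Let $M\in\cA(V)$. Choose $c\ne0$ in $V$ that kills the torsion of $\omega(M)$. Then $cM\in\cE(V)$, so we may replace $M$ by the kernel of $c$. We can now write
\[ \omega(M)\simeq V/\pi_1\oplus\dots\oplus V/\pi_m,\qquad \pi_1\mid\pi_2\mid\dots\mid\pi_m, \]
where the $\pi_i$ are nonzero nonunits. The module $\omega(M/\pi_1M)$ is free over $V/\pi_1$, and $\omega(\pi_1M)$ has fewer than $m$ cyclic summands. By induction on $m$ and Lemma~\ref{lem:flat}, we may assume that $M\in\cE(V/\pi)$ for some nonzero nonunit $\pi$.

Let $\fp$ be the radical of $\pi V$. It is a prime ideal. Put $W=V/\fp$. We claim that $V\to W$ has a section as a map of $\C$-algebras. The localization $V_\fp$ is again a henselian valuation ring, and it has residue characteristic zero. Hence a maximal subfield of $V_\fp$ containing $\C$ maps isomorphically onto the residue field $\mathrm{Frac}(W)$. Since $\fp V_\fp=\fp$, the inverse image of $W$ in $V_\fp$ is $V$. So the section $\mathrm{Frac}(W)\to V_\fp$ restricts to a section $\sigma\colon W\to V$, as claimed.

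Set
\[ L=(M\otimes_{V/\pi}W)\otimes_{W,\sigma}V\in\cE(V). \]
The objects $L/\pi L$ and $M$ of $\cE(V/\pi)$ become isomorphic over $W$. The ring $W$ is the filtered colimit of the rings $V/a$, where $a\in\fp$ divides $\pi$. By Lemma~\ref{lem:basic}(3), there is such an $a$ with
\[ M/aM\simeq L/aL . \]
As $a$ lies in the radical of $\pi V$, some power of $a$ kills $M$. The filtration of $M$ by the subobjects $a^iM$ is therefore finite. Each graded piece is a quotient of $M/aM$, hence of $L$.
\end{proof}

\begin{cor} \label{cor:valuation}
Let $V$ be a henselian valuation ring.
\begin{enumerate}
\item The map $K(\cE(V))\to K(\cC(V))$ is an equivalence.
\item The functor $\colim\cC(R)\to\cC(V)$ is an equivalence, where $R$ runs through the finitely generated subalgebras of $V$.
\end{enumerate}
\end{cor}

\begin{proof}
The category $\cB(V)$ is closed under quotients and finite sums. It is also closed under subobjects: a subobject of a quotient of $L\in\cE(V)$ is a quotient of its inverse image in $L$, and this inverse image lies in $\cE(V)$. By Propositions~\ref{prop:t} and~\ref{prop:filtration}, the three parts of Theorem~\ref{thm:K} apply in turn to the inclusions
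\[ \cE(V)\subset\cB(V)\subset\cA(V)\subset\cC(V). \]
This proves (1).

The functor in (2) is exact, and it is fully faithful by Lemma~\ref{lem:basic}(2). So its essential image is a stable subcategory. This subcategory contains $\cE(V)$ by Lemma~\ref{lem:basic}(3). It contains $\cB(V)$, whose objects are cones of monomorphisms in $\cE(V)$. It then contains $\cA(V)$ by Proposition~\ref{prop:filtration}, and finally all of $\cC(V)$ because the $t$-structure is bounded.
\end{proof}

\section{Group completion} \label{sec:gp}

Denote by $\mathbf S_\bullet\cC$ and $\mathbf S_\bullet\cE$ the simplicial prestacks $R\mapsto S_\bullet\cC(R)$ and $R\mapsto S_\bullet\cE(R)$. In degree one they are $\bfPerf_\star(X)$ and $\bfVect_\star(X)$.

\begin{lem}[{cf.\ \cite[\S 4]{Blanc}}] \label{lem:Segal}
The canonical maps of $\mathbb E_\infty$-spaces
\[ |\bfPerf_\star(X)|\to\Omega\colim|\mathbf S_\bullet\cC|,\qquad |\bfVect_\star(X)|\to\Omega\colim|\mathbf S_\bullet\cE| \]
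are group completions. The first one is an equivalence.
\end{lem}

\begin{proof}
A point of $S_n\cC(R)$ is the same thing as a triple $(E_\bullet,Q,\varphi)$, where $E_\bullet\in S_{n-1}\cC(R)$, $Q\in\cC(R)$, and $\varphi\colon Q[-1]\to E_{n-1}$ is a morphism. One recovers $E_n$ as the cone of $\varphi$. Multiplying $\varphi$ by a scalar $t\in R$ defines an $\mathbb A^1$-homotopy, which shows that
\[ \mathbf S_n\cC\to\mathbf S_{n-1}\cC\times\mathbf S_1\cC \]
is an $\mathbb A^1$-homotopy equivalence, with inverse given by $\varphi=0$. This homotopy does not change the graded pieces. Since $\cE(R)$ is closed under extensions, it preserves $\mathbf S_n\cE$.

It follows that $|\mathbf S_\bullet\cC|$ and $|\mathbf S_\bullet\cE|$ satisfy the Segal condition. They are thus monoid objects in $\mathbb E_\infty$-spaces. By the Eckmann--Hilton argument, they are the bar constructions of their terms of degree one. This proves the first assertion.

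For the second, we need to see that $\pi_0|\bfPerf_\star(X)|$ is a group. Every component contains a complex point $E$. The cone of $t\cdot\mathrm{id}_E$ is a family over $\mathbb A^1$, with fiber $E\oplus E[1]$ at $t=0$ and fiber $0$ at $t=1$. Hence $E[1]$ is an inverse of $E$.
\end{proof}

\begin{thm} \label{thm:group_completion}
For $\star\in\{\rB,\dR,\Dol\}$, the map $|\bfVect_\star(X)|\to|\bfPerf_\star(X)|$ is a group completion.
\end{thm}

\begin{proof}
Consider the morphism of prestacks
\[ f\colon\colim\mathbf S_\bullet\cE\to\colim\mathbf S_\bullet\cC, \]
the colimits being taken over the simplicial direction. Let $V$ be a henselian valuation ring. By Lemma~\ref{lem:basic}(3) and Corollary~\ref{cor:valuation}(2), the stalk of $f$ at $V$ is the map
\[ \colim S_\bullet\cE(V)\to\colim S_\bullet\cC(V). \]
Both spaces are connected, and the induced map of loop spaces is an equivalence by Corollary~\ref{cor:valuation}(1). So this stalk is an equivalence, and Lemma~\ref{lem:stalks} shows that $|f|$ is an equivalence. As realization commutes with colimits, the theorem follows from Lemma~\ref{lem:Segal}.
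\end{proof}

\section{Nonabelian Hodge theory for perfect complexes}

We need one topological preliminary. Put $G=\GL_r(\C)$ and $K=\rU(r)$. Let $Y\in\Sch$ be a $G$-scheme with a good quotient $q\colon Y\to M$, where $M\in\Sch$. We identify these schemes with their spaces of complex points. For $H\subset Y$ and $O\subset M$ we write $H_O=H\cap q^{-1}(O)$.

\begin{defin}
A \emph{core} of $Y$ is a $K$-stable subspace $H\subset Y$ such that:
\begin{enumerate}
\item the map $H\to M$ is proper, and each of its fibers is exactly one $K$-orbit;
\item for every $h\in H$, the orbit $Gh$ is closed and $K_h$ is a maximal compact subgroup of $G_h$.
\end{enumerate}
\end{defin}

Condition (1) implies that $H/K\to M$ is a homeomorphism. Condition (2) implies that $Kh\to Gh$ is a homotopy equivalence. We do not assume that $H$ is semialgebraic.

\begin{lem} \label{lem:core}
The inclusion of a core $H\subset Y$ is a weak homotopy equivalence.
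\end{lem}

\begin{proof}
By McCord's local criterion \cite[Theorem 6]{McCord}, it suffices to show that every $m\in M$ has arbitrarily small open neighbourhoods $O$ for which $H_O\to Y_O$ is a weak equivalence. We may therefore assume that $M$, and hence $Y$, is affine.

Partition $M$ according to the conjugacy class of the stabilizer of the closed orbit. This partition is finite and constructible \cite{Luna}. Choose a semialgebraic triangulation of a compact neighbourhood of $m$, compatible with the partition and having $m$ as a vertex. Rescaling the star of $m$ gives arbitrarily small compact neighbourhoods $C$ of $m$ with the following property: $C$ is a cone with vertex $m$, and each ray of $C\smallsetminus\{m\}\simeq L\times(0,1]$ lies in a single part. Let $O\subset C$ be the open cone.

Fix $h\in H$ over $m$. We claim that $Kh\to H_O$ is a weak equivalence when $C$ is small. By the tube theorem \cite[II.5.4]{Bredon}, an invariant neighbourhood of $Kh$ in $H$ retracts equivariantly onto $Kh$. By properness, this neighbourhood contains $H_C$ for small $C$. Let $N\subset H_C$ be the fiber of the retraction over $h$. It is a compact $K_h$-space, and
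\[ H_C\simeq K\times_{K_h}N,\qquad N/K_h\simeq C . \]
The only point of $N$ over $m$ is $h$.

By condition (2), the stabilizers of the points of $N$ over a given ray are isomorphic compact Lie groups. By the tube theorem again, the stabilizer of a point near $z\in N$ is conjugate in $K_h$ to a subgroup of $K_z$. A compact Lie group is not isomorphic to a proper closed subgroup of itself. Hence the $K_h$-orbit type is constant along each ray. We can now apply the covering homotopy theorem of Palais \cite[II.7.1]{Bredon} over the successive intervals $[\frac1{j+1},\frac1j]$. It gives a homeomorphism
\[ N\smallsetminus\{h\}\simeq N_1\times(0,1] \]
over $L\times(0,1]$, with $N_1$ compact. Since $N$ is compact, it is the cone on $N_1$. Thus $H_O\to Kh$ is a fiber bundle whose fibers are open cones. This proves the claim.

Next, embed $Y$ equivariantly as a closed subset of a representation of $G$ with a $K$-invariant Hermitian norm. Let $H'\subset Y$ be the Kempf--Ness set, which consists of the points of minimal norm in their orbit. By \cite{Neeman,Schwarz}, $H'$ is a core, and there is a deformation retraction of $Y$ onto $H'$ that preserves the fibers of $q$. Choose $h'\in H'$ over $m$, and take $C$ so small that the claim also holds for $H'$. Then $Kh'\to H'_O\to Y_O$ is a weak equivalence. As $Kh'\to Gh'$ is an equivalence, so is $Gh'\to Y_O$.

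Finally, $Gh=Gh'$, since the fiber over $m$ contains a unique closed orbit. It follows that $Kh\to Y_O$ is a weak equivalence. By the claim, so is $H_O\to Y_O$.
\end{proof}

Let $\Rep_\star(r)$ be the scheme that parametrizes objects $E$ of $\bfVect_\star(X)$ together with a frame $\omega(E)\simeq\cO^r$. Let $\Har_\star(r)\subset\Rep_\star(r)(\C)$, for $\star\in\{\dR,\Dol\}$, be the subspace of objects that admit a harmonic metric for which the frame is unitary. This is the space denoted $R^J$ in \cite{SimII}. We recall the results on which the proof of Theorem~\ref{thm:Simpson} is built.

\begin{thm}[{\cite{SimHiggs}, \cite[\S 4]{SimI}, \cite[\S\S 6--7]{SimII}}] \label{thm:harmonic}
\begin{enumerate}
\item The scheme $\Rep_\star(r)$ is quasi-projective and has $M_\star(X,r)$ as a good quotient. The closed orbits are those of the semisimple objects.
\item Monodromy is a $G$-equivariant homeomorphism $\Rep_{\dR}(r)(\C)\simeq\Rep_{\rB}(r)(\C)$.
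\item For $\star\in\{\dR,\Dol\}$, an object admits a harmonic metric if and only if it is semisimple. The metric is then unique up to an automorphism of the object.
\item For $\star\in\{\dR,\Dol\}$, the map $\Har_\star(r)\to M_\star(X,r)(\C)$ is proper.
\item Passing through harmonic bundles defines a $K$-equivariant homeomorphism $\Har_{\Dol}(r)\simeq\Har_{\dR}(r)$.
\end{enumerate}
\end{thm}

\begin{prop} \label{prop:bundles}
There are equivalences of $\mathbb E_\infty$-spaces
\[ |\bfVect_{\Dol}(X)|\simeq|\bfVect_{\dR}(X)|\simeq|\bfVect_{\rB}(X)|\simeq\coprod_r\mathrm{Hom}(\Gamma,\GL_r(\C))_{h\GL_r(\C)} . \]
\end{prop}

\begin{proof}
The disjoint union over $r$ of the action groupoids of $\GL_r$ on $\Rep_\star(r)$ is a permutative groupoid under block sum. Forgetting the frame is a symmetric monoidal functor from it to $\bfVect_\star(X)$. This functor is an equivalence over local rings, because $\omega(E)$ is then free. Lemma~\ref{lem:stalks} therefore gives an equivalence of $\mathbb E_\infty$-spaces
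\[ \coprod_r\Rep_\star(r)(\C)_{h\GL_r(\C)}\simeq|\bfVect_\star(X)| . \]
Monodromy respects block sums. In view of Theorem~\ref{thm:harmonic}(2), we obtain the last two equivalences of the statement.

Now let $\star\in\{\dR,\Dol\}$. We check that $\Har_\star(r)$ is a core of $\Rep_\star(r)$. Condition (1), and the closedness of the orbits, follow from parts (1), (3) and (4) of Theorem~\ref{thm:harmonic}. A harmonic bundle is an orthogonal sum $\bigoplus E_i\otimes\C^{n_i}$, where the $E_i$ are pairwise nonisomorphic simple harmonic bundles and $\C^{n_i}$ has its standard metric. For a unitary frame $h$ we thus have
\[ K_h=\prod\rU(n_i)\subset\prod\GL_{n_i}(\C)=G_h, \]
which completes the verification of condition (2).

By Lemma~\ref{lem:core}, the map
\[ \coprod_r\Har_\star(r)_{h\rU(r)}\longrightarrow\coprod_r\Rep_\star(r)(\C)_{h\GL_r(\C)} \]
is an equivalence. Orthogonal sums of harmonic bundles are harmonic, and permutation matrices are unitary. So this map comes from a strict morphism of topological permutative groupoids, and it is a map of $\mathbb E_\infty$-spaces. The homeomorphisms of Theorem~\ref{thm:harmonic}(5) also respect block sums. They identify the sources for $\star=\Dol$ and $\star=\dR$, and this gives the first equivalence.
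\end{proof}

We can now prove the main theorem.

\begin{thm} \label{thm:main}
Let $X$ be a connected smooth complex projective variety with a base point $x$. There are equivalences of infinite loop spaces
\[ |\bfPerf_{\Dol}(X)|\simeq|\bfPerf_{\dR}(X)|\simeq|\bfPerf_{\rB}(X)|\simeq\Omega^\infty K^{\mathrm{def}}(\pi_1(X,x)). \]
They are the essentially unique infinite loop maps that extend the equivalences of Proposition~\ref{prop:bundles}.
\end{thm}

\begin{proof}
Apply group completion to Proposition~\ref{prop:bundles}. By Theorem~\ref{thm:group_completion}, the first three terms become the spaces $|\bfPerf_\star(X)|$. The last term becomes $\Omega^\infty K^{\mathrm{def}}(\Gamma)$ by definition. Uniqueness is the universal property of group completion.
\end{proof}

\begin{cor}
\begin{enumerate}
\item The integral homology rings of the three stacks $\bfPerf_\star(X)$, with the product given by direct sum, are isomorphic. Each is obtained from $\bigoplus_r\rH_*^{\GL_r(\C)}(\mathrm{Hom}(\Gamma,\GL_r(\C));\mathbb Z)$ by inverting the classes of points.
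\item Let $f\colon X'\to X$ be a morphism of connected smooth projective varieties which is an isomorphism on fundamental groups. Then pullback is an equivalence $|\bfPerf_\star(X)|\to|\bfPerf_\star(X')|$ for each $\star$.
\end{enumerate}
\end{cor}

\begin{proof}
Statement (1) follows from the group completion theorem \cite{MS}. For (2), choose compatible base points. Pullbacks of harmonic bundles are harmonic, so all the above equivalences commute with $f^*$. The statement is then read off from the last term of Theorem~\ref{thm:main}.
\end{proof}

\begin{rem}
Theorem~\ref{thm:group_completion} is not special to Hodge theory. Let $A$ be a dg algebra of finite type in the sense of \cite{TV}, concentrated in degrees $\le0$. Let $\cC(R)$ be the category of $A\otimes R$-modules that are perfect over $R$. Since $A$ is smooth and $\rH^0(A)$ is finitely presented, Lemma~\ref{lem:basic} holds, with $\cE(R)$ the category of $\rH^0(A)\otimes R$-modules that are finite projective over $R$. The rest of the proof is the same as in the Betti case. Thus the realization of the moduli stack of $A$-modules with finite-dimensional cohomology is the group completion of the realization of the stack of representations of $\rH^0(A)$.
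\end{rem}

\end{document}
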